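\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}

\title{Malcev's problem and the Atiyah conjecture for\\ a-T-menable groups acting on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the group algebra of a countable left-orderable group which has the Haagerup property, possibly after dividing by an amenable normal subgroup. We prove that the cost of every finitely presented module over it is an integer. It follows that such a group satisfies the strong Atiyah conjecture, and that its group algebra over any field embeds in a division ring. This answers Malcev's embedding question for these groups.
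\end{abstract}

\section{Introduction}

A countable group is \textit{left-orderable} exactly when it can be realized as a group of increasing homeomorphisms of the real line. Its group algebras have no zero divisors, and a question of Malcev \cite[Problem 1.6]{Kou} asks whether they embed in division rings. Over $\mathbb C$, a positive answer would follow from the \textit{strong Atiyah conjecture}, which for a torsion-free group $G$ predicts that every matrix over $\mathbb C[G]$ has integral von Neumann rank.

Malcev and Neumann constructed the embedding for bi-orderable groups, and Dubrovin for the universal cover of $\mathrm{SL}_2(\mathbb R)$; see \cite{Ber,BD}. Linnell proved the integrality for $1\times 1$ matrices over any left-orderable group \cite{L92}. Jaikin-Zapirain and L\'opez-\'Alvarez proved the Atiyah conjecture for \textit{locally indicable} groups, those whose nontrivial finitely generated subgroups all map onto $\mathbb Z$ \cite{JL}. It has recently been proved for torsion-free hyperbolic groups as well \cite{BMM}. In positive characteristic, the embedding problem is open even for locally indicable groups \cite{J,FGS}, and there are group algebras without zero divisors which embed in no division ring \cite{MD}.

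An amenable left-orderable group is locally indicable. Witte Morris obtained this from an invariant probability measure on the space of orders \cite{W}, and Deroin from one on an almost-periodic compactification of the line \cite{D}. In this note we replace amenability by the \textit{Haagerup property}, or \textit{a-T-menability}: the constant function $1$ is a pointwise limit of positive definite functions vanishing at infinity \cite{CCJJV}. This property is shared by amenable groups, free groups, groups acting properly on CAT(0) cube complexes \cite{NR}, Thompson's groups \cite{F}, and countable subgroups of $\mathrm{GL}_2$ over any field \cite{GHW}. Witte Morris's theorem fails in this generality.

We prove that if $G$ is left-orderable, and if $G/A$ has the Haagerup property for some amenable normal subgroup $A$, then \textit{the group algebra of $G$ over every field embeds in a division ring, and $G$ satisfies the strong Atiyah conjecture over $\mathbb C$} (Theorems \ref{t:malcev} and \ref{t:atiyah}). Nothing is assumed on the regularity or on the dynamics of the action on the line. For the locally indicable groups of this class we obtain Hughes-free division rings in every characteristic, as conjectured in \cite{J}. The lift to the line of Thompson's group $T$ is an example which is not locally indicable. We do not settle either problem for arbitrary left-orderable groups.

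Both results follow from the integrality of the \textit{cost} of a module (Theorem \ref{t:main}), a linear version of Gaboriau's cost \cite{Gab}. To prove it, we run Gaussian elimination with two orders at once. One is the left order, which is deterministic and therefore produces integers. The other comes from a random height function, which allows the group to be cut along sparse walls. Counting with a random order goes back to Kieffer \cite{K} and underlies the theory of minimal spanning forests \cite{LPS}. For amenable groups, ranks of modules were defined by counting in \cite{E}. The point here is to choose the height so that its finite minimax values are always attained.

\section{Random heights}\label{s:heights}

Throughout, $G$ is a countable group, and $A$ is an amenable normal subgroup such that $Q=G/A$ has the Haagerup property.

A \textit{$G$-space} is a standard probability space with a measure preserving action of $G$. We discard null sets, and pass to extensions of $G$-spaces, such as products, without comment. Write $[k]=\{1,\dots,k\}$. The elements of $G\times[k]$ are called \textit{sites}, and $G$ acts on them by left multiplication. A \textit{random subset} $W$ of $G\times[k]$ will always be a measurable and \textit{equivariant} map from a $G$-space to the set of subsets; the same convention applies to random partitions. Its \textit{density} is
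\[ \dens W=\sum_{i=1}^k \mathbb P\big((e,i)\in W\big). \]
Two random subsets related by a measurable equivariant bijection have the same density. This is the mass transport principle: sum over $g,i,j$ the probability that $(e,i)$ is sent to $(g,j)$, which is also the probability that $(g^{-1},i)$ is sent to $(e,j)$.

We use the conventions $\max\emptyset=-\infty$ and $\inf\emptyset=+\infty$.

\begin{proposition}\label{p:height}
There are a $G$-space $\Omega$ and integrable real random variables $c(g)=c_\omega(g)$, $g\in G$, with the following properties.
\begin{enumerate}
\item[(a)] For $h\in G$, the number $b(h,\omega)=c_{h\omega}(hg)-c_\omega(g)$ does not depend on $g$.
\item[(b)] Almost surely, $c(g)=c(g')$ if and only if $gA=g'A$.
\item[(c)] For every family $\mathcal F$ of finite subsets of $G$, almost surely the infimum
\[ \theta(c)=\inf_{F\in\mathcal F}\ \max_{g\in F}c(g) \]
is either $\pm\infty$ or attained.
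\end{enumerate}
\end{proposition}

Such a function $c$ will be called a \textit{height}. We build it from the classical Gaussian fields attached to positive definite functions; see \cite[Chapter 2]{CCJJV}.

\begin{proof}
It suffices to construct $c$ on $Q$ and to pull it back. Normalizing positive definite functions and taking their squared moduli, we find positive definite functions $\varphi_k:Q\to[0,1]$, $k\geq 1$, which vanish at infinity and satisfy $\varphi_k(e)=1$. After extraction, $\sum_k k^2(1-\varphi_k(q))<\infty$ for every $q\in Q$. Let $\varphi_0$ be the indicator function of $e$. Let $X_0,X_1,\dots$ be independent centered Gaussian fields on $Q$, with $\mathbb E\,X_k(p)X_k(q)=\varphi_k(p^{-1}q)$. The group acts on them by translation. Set
\[ c(q)=X_0(q)+\sum_{k\geq1}k\,\big(X_k(q)-X_k(e)\big). \]
The series converges almost surely and in $L^2$. Property (a) is clear, and (b) is ensured by the term $X_0$.

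Fix $k\geq 1$, and put $c^t=c-t(1-\varphi_k)$. The function $c^t$ is obtained from $c$ by adding $(t/k)\varphi_k$ to $X_k$. This operation shifts the standard Gaussian variable $X_k(e)$ by $t/k$, and does not change the field $X_k-X_k(e)\varphi_k$, which is independent of $X_k(e)$. Hence, for every bounded Borel function $\Phi$ on $\mathbb R^Q$,
\begin{equation}\label{eq:shift}
|\mathbb E\,\Phi(c^t)-\mathbb E\,\Phi(c)|\leq \|\Phi\|_\infty/k\qquad(0\leq t\leq1).
\end{equation}

We now prove (c). Let $B\subset\mathbb R^Q$ be the Borel set of functions $f$ such that $\theta(f)$ is finite and is not a value of $f$. We first show that $c\notin B$ almost surely. If $\theta(c)$ is infinite, then $\theta(c^t)=\theta(c)$ for all $t$. Otherwise $t\mapsto\theta(c^t)$ is nonincreasing and $1$-Lipschitz. We claim that its right derivative is $-1$ at every $t$ such that $c^t\in B$.

Indeed, write $\theta=\theta(c^t)$ and let $0<\eta<1$. The set $F_0=\{\varphi_k>\eta\}$ is finite, so there is $\delta>0$ such that $|c^t-\theta|\geq\delta$ on $F_0$. Given $0<s<\delta$, choose $F\in\mathcal F$ on which $c^t<\theta+\eta s$. On $F\cap F_0$ we have $c^{t+s}\leq c^t\leq\theta-\delta$. On $F\setminus F_0$ we have $c^{t+s}\leq\theta+\eta s-(1-\eta)s$. Thus
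\[ \theta-s\leq\theta(c^{t+s})\leq\theta-(1-2\eta)s, \]
which proves the claim.

Let $\Phi=\arctan\theta$, and let $\Psi$ be equal to $1/(1+\theta^2)$ on $B$ and to $0$ elsewhere. The claim gives
\[ \Phi(c)-\Phi(c^1)\geq\int_0^1\Psi(c^t)\,dt. \]
Taking expectations and using (\ref{eq:shift}) on both sides, we get $\pi/(2k)\geq\mathbb E\,\Psi(c)-1/k$. Since $k$ is arbitrary, $\mathbb P(c\in B)=0$.

It remains to treat the event $\theta(c)=c(q)$, for a fixed $q\in Q$. We have $\theta(c)=\min(\theta_0,\max(c(q),\theta_1))$, where $\theta_0$ and $\theta_1$ are the infima associated with the families $\{F\in\mathcal F:q\notin F\}$ and $\{F\setminus\{q\}:q\in F\in\mathcal F\}$. Neither depends on $X_0(q)$, so almost surely both differ from $c(q)$. Then $\theta(c)=c(q)$ forces $\theta_1<c(q)$, and some $F\in\mathcal F$ has maximum exactly $c(q)$.
\end{proof}

We need two kinds of random partitions of $G$. Given $L>0$ and a uniformly distributed $u\in\mathbb R/L\mathbb Z$, independent of everything else, the \textit{slabs} of width $L$ are the sets
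\[ \{g\in G:\ t\leq c(g)<t+L\},\qquad t\in u+L\mathbb Z. \]
We call $t$ the \textit{bottom} of the slab. This partition is equivariant for the measure preserving action $h(\omega,u)=(h\omega,u+b(h,\omega))$. Given $c$, two elements $g,g'$ lie in different slabs with probability at most $|c(g)-c(g')|/L$.

The second partition is only needed when $A$ is nontrivial.

\begin{proposition}\label{p:blocks}
There is a sequence of random partitions of $G$ into finite sets, called blocks, each contained in a coset of $A$, such that any given finite subset of a coset of $A$ lies in a single block with probability tending to $1$.
\end{proposition}

\begin{proof}
Give the elements of $G$ independent uniform labels in $[0,1]$. Let $F\subset A$ be finite and nonempty, and send each $g$ to the element of $gF$ with the least label. The blocks are the fibers of this map. A nonempty finite set $S\subset A$, or any left translate of it, lies in one block with probability at least $|\bigcap_{s\in S}sF|/|SF|$. This tends to $1$ when $F$ runs through a F\o lner sequence of $A$.
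\end{proof}

\section{Modules of integral cost}\label{s:cost}

From now on, $G$ is also equipped with a left-invariant total order. We order the sites of $G\times[k]$ lexicographically; this order is $G$-invariant.

Let $\Lambda=E*G$ be a \textit{crossed product} of $G$ with a division ring $E$. This means that $\Lambda$ is a ring containing $E$, with a left $E$-basis of units $\bar g$, $g\in G$, such that $\bar e=1$, $\bar gE=E\bar g$ and $\bar g\bar h\in E\,\overline{gh}$. The main example is the group algebra over a field. Modules are left modules, and elements of $\Lambda^k$ are rows.

The left $E$-vector space $\Lambda^k$ has a basis indexed by the sites. Each vector $x$ has a finite support $\supp x\subset G\times[k]$. If $x\neq0$, its \textit{leading site} $\lead x$ is the least element of its support. For a set $W$ of sites, $E[W]$ denotes the space of vectors supported in $W$. Multiplication by $\bar g$ translates supports, and defines an action of $G$ on the set of $E$-subspaces. A \textit{random subspace} $V$ is an equivariant map from a $G$-space to this set such that, for each finite set $F$, the event that $F$ is the support of a vector of $V$ is measurable. In all the examples below, this event is a countable union of cylinder events of a random subset.

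Let $R$ be a finitely generated submodule of a module $N$. Consider all the homomorphisms $\pi:\Lambda^l\to N$, with $l$ finite, and all the random subsets $W\subset G\times[l]$ such that $\pi(E[W])\supset R$ almost surely. The infimum of the densities of these subsets is denoted by $\cost_N(R)$. The \textit{cost} of a finitely generated module is $\cost(N)=\cost_N(N)$. By lifting generators and taking independent unions, we see that
\begin{equation}\label{eq:subadd}
\cost(N/R)\leq\cost(N)\leq\cost_N(R)+\cost(N/R)\leq\cost(R)+\cost(N/R).
\end{equation}

\begin{theorem}\label{t:main}
For every finitely generated submodule $R$ of $\Lambda^m$, there is an integer $r$ such that
\[ \cost_{\Lambda^m}(R)=r\qquad\text{and}\qquad\cost(\Lambda^m/R)=m-r. \]
\end{theorem}

We attach to each site a threshold, which measures how far down a vector can be pushed while that site remains leading. The proof has two steps. First, we show that every finite threshold allows one generator to be eliminated. Then we show that every threshold equal to $-\infty$ gives a relation modulo a sparse set of sites.

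Let $V$ be a random subspace of $\Lambda^k\oplus\Lambda^l$, and let $c$ be a height independent of $V$. The height of a site $(g,i)$ is $c(g)$, and the height $c(y)$ of a vector $y$ is the maximum of the heights of the sites in its support. The \textit{threshold} of $s\in G\times[k]$ is
\[ \theta_V(s)=\inf\{c(y):\ (x,y)\in V,\ x\neq0,\ \lead x=s\}. \]
By Proposition \ref{p:height}(a), the set $T_V$ of sites with $\theta_V(s)\neq\pm\infty$ is a random subset.

\begin{lemma}\label{l:exchange}
Let $Y$ be the projection of $V$ to $\Lambda^l$. For every $\varepsilon>0$ there is a random subset $W\subset G\times[l]$ such that
\[ Y+E[W]=\Lambda^l\qquad\text{and}\qquad\dens W\leq l-\dens T_V+\varepsilon. \]
\end{lemma}

\begin{proof}
Condition on $V$ and apply Proposition \ref{p:height}(c). Almost surely, each $s\in T_V$ has a \textit{witness} $(x_s,y_s)\in V$ with $\lead x_s=s$ and $c(y_s)=\theta_V(s)$. We choose the support $F_s$ of $y_s$ measurably and equivariantly: if $s=(g,i)$, we ask that $g^{-1}F_s$ come first in a fixed enumeration of the finite sets of sites. Only $F_s$ needs to be measurable, and the witness with this support may be chosen arbitrarily.

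There is a unique coset $C_s$ of $A$ on which $c$ equals $\theta_V(s)$. Let $y_s^+$ be the restriction of $y_s$ to $C_s\times[l]$. We claim that, for each coset $C$, \textit{the vectors $y_s^+$ with $C_s=C$ are linearly independent}. Suppose that $\sum\lambda_sy_s^+=0$ is a nontrivial finite relation, and let $s_0$ be the least site with $\lambda_{s_0}\neq0$. Then $(x,y)=\sum\lambda_s(x_s,y_s)$ belongs to $V$ and satisfies $\lead x=s_0$ and $c(y)<\theta_V(s_0)$. This contradicts the definition of the threshold.

Take slabs of width $L$, an independent partition into blocks, and a number $\delta>0$. Call $s\in T_V$ \textit{good} if $F_s$ lies over a single slab, the support of $y_s^+$ lies over a single block, and the remaining sites of $F_s$ have height at most $\theta_V(s)-\delta$. Each $F_s$ is finite. Hence, by dominated convergence, we can choose $L$, $\delta$ and the blocks so that the good sites have density at least $\dens T_V-\varepsilon$.

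Let $\beta$ be a block, and $c(\beta)$ the common height of its elements. Let $T_\beta$ be the set of good sites $s$ such that $y_s^+$ is supported in $\beta\times[l]$. By the claim, $T_\beta$ is finite, and the matrix with rows $y_s^+$, $s\in T_\beta$, has an invertible square submatrix of size $|T_\beta|$. Combining the vectors $y_s$ according to its inverse, we find a set $P\subset\beta\times[l]$ with $|P|=|T_\beta|$ and the following property:
\begin{quote}
each $p\in P$ lies in the support of a vector of $Y$ whose other sites either belong to $(\beta\times[l])\setminus P$, or lie over the slab of $\beta$ at height at most $c(\beta)-\delta$.
\end{quote}
This property is measurable. Let $P_\beta$ be the lexicographically first subset of $\beta\times[l]$ of cardinality $|T_\beta|$ which has it, and let $W$ be the complement of $\bigcup_\beta P_\beta$. Matching $T_\beta$ with $P_\beta$ in increasing order and using mass transport, we get $\dens W\leq l-\dens T_V+\varepsilon$.

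Modulo $Y+E[W]$, the basis vector at any site is a finite combination of basis vectors which lie over the same slab and are lower by at least $\delta$. After at most $1+L/\delta$ rounds of such substitutions nothing is left. Hence $Y+E[W]=\Lambda^l$.
\end{proof}

We record a special case. Let $\Sigma\subset\Lambda^k$ be a random subspace, and $\lead\Sigma$ the set of leading sites of its nonzero vectors. For $V=\{(x,x):x\in\Sigma\}$, the threshold of a site is at least its height, so $T_V=\lead\Sigma$. Therefore there is a random subset $W$ with
\begin{equation}\label{eq:diagonal}
\Sigma+E[W]=\Lambda^k\qquad\text{and}\qquad\dens W\leq k-\dens(\lead\Sigma)+\varepsilon.
\end{equation}

\begin{lemma}\label{l:free}
We have $\cost(\Lambda^m)=m$.
\end{lemma}

\begin{proof}
Clearly $\cost(\Lambda^m)\leq m$. Let $\pi:\Lambda^l\to\Lambda^m$ and $W_0\subset G\times[l]$ satisfy $\pi(E[W_0])=\Lambda^m$ almost surely. Put $V=\{(\pi(y),y):y\in E[W_0]\}$, and let $s\in G\times[m]$. The basis vector at $s$ lies in $\pi(E[W_0])$, so $\theta_V(s)<+\infty$. Only finitely many basis vectors of $\Lambda^l$ have an image whose support contains $s$, and one of them must occur in any $y$ with $\lead\pi(y)=s$. So $\theta_V(s)>-\infty$, and $\dens T_V=m$.

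Lemma \ref{l:exchange} gives $W$ with $W_0\cup W=G\times[l]$ and $\dens W\leq l-m+\varepsilon$. Hence $\dens W_0\geq m-\varepsilon$.
\end{proof}

For the second step, write $R=\Lambda^nM$, where $M$ is an $n\times m$ matrix over $\Lambda$. Let $\theta$ be the threshold associated with the graph
\[ V_M=\{(x,xM):x\in\Lambda^n\}. \]
It never takes the value $+\infty$. Let $S\subset G$ be a finite set containing the supports of the entries of $M$. For slabs of width $L$, define the \textit{walls} by
\[ Z_L=\{h\in G:\ h\text{ and }ha^{-1}\text{ lie in different slabs for some }a\in S\}. \]
Their density is at most $L^{-1}\sum_{a\in S}\mathbb E\,|c(a^{-1})-c(e)|$, which tends to $0$ as $L\to\infty$.

\begin{lemma}\label{l:walls}
If $\theta(s)=-\infty$, there is a nonzero $x'\in\Lambda^n$ such that $\lead x'=s$ and $x'M\in E[Z_L\times[m]]$.
\end{lemma}

\begin{proof}
Let $t$ be the bottom of the slab over which $s$ lies. Choose $x$ with $\lead x=s$ and $c(xM)<t$. Write $x=x'+x''$, where $x'$ is supported at heights $\geq t$ and $x''$ at heights $<t$. Then $\lead x'=s$.

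Let $(h,i)\in\supp(x'M)$. There is $a\in S$ with $c(ha^{-1})\geq t$, so $h\in Z_L$ if $c(h)<t$. If $c(h)\geq t$, then $(h,i)\notin\supp(xM)$, and hence $(h,i)\in\supp(x''M)$. In that case there is $a\in S$ with $c(ha^{-1})<t$, and again $h\in Z_L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For $j\in[n]$, let $p_j$ be the probability that $\theta(e,j)=-\infty$. Let $r$ be the number of indices $j$ with $p_j=0$. Then $\dens T_{V_M}\geq r$, and Lemma \ref{l:exchange} gives
\begin{equation}\label{eq:first}
\cost(\Lambda^m/R)\leq m-r.
\end{equation}

Let $\varepsilon>0$. Choose $\nu$ such that $(1-p_j)^\nu<\varepsilon$ whenever $p_j>0$, and then $L$ such that $\nu\dens Z_L<\varepsilon$. Take $\nu$ independent copies of the height and of its slabs, and let $Z$ be the union of their walls. Consider the random subspace
\[ \Sigma=\{x\in\Lambda^n:\ xM\in E[Z\times[m]]\}. \]
By Lemma \ref{l:walls}, a site belongs to $\lead\Sigma$ as soon as its threshold is $-\infty$ in one of the copies. Therefore $\dens(\lead\Sigma)\geq(n-r)(1-\varepsilon)$. Now (\ref{eq:diagonal}), which uses a new independent height, gives a random subset $W\subset G\times[n]$ of density at most $r+(n+1)\varepsilon$ with $\Sigma+E[W]=\Lambda^n$. Multiplying by $M$, we get
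\[ R\subset E[Z\times[m]]+E[W]\,M. \]
The sets $Z\times[m]$ and $W$ have total density at most $r+(m+n+1)\varepsilon$. Hence
\begin{equation}\label{eq:second}
\cost_{\Lambda^m}(R)\leq r.
\end{equation}
By Lemma \ref{l:free} and (\ref{eq:subadd}), the left hand sides of (\ref{eq:first}) and (\ref{eq:second}) add up to at least $m$. So both inequalities are equalities.
\end{proof}

\section{Division rings and von Neumann ranks}\label{s:applications}

\begin{theorem}\label{t:malcev}
Let $G$ be a countable left-orderable group having an amenable normal subgroup $A$ such that $G/A$ has the Haagerup property. Then every crossed product $E*G$ with a division ring $E$ embeds in a division ring $D$. In particular, so does the group algebra of $G$ over any field.

One can moreover choose $D$ so that, for every subgroup $H$, elements $\bar g$ taken in distinct cosets $Hg$ are left linearly independent over the division subring $D_H$ generated by $E*H$.
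\end{theorem}

\begin{proof}
We use the following theorem of Malcolmson \cite{Mal}; see also \cite[Chapter 7]{Sch}. Let $d$ be a function from the isomorphism classes of finitely presented modules over a ring $\Lambda$ to the nonnegative integers. Suppose that $d(\Lambda)=1$, that $d$ is additive on direct sums, and that
\[ d(N_3)\leq d(N_2)\leq d(N_1)+d(N_3) \]
for every exact sequence $N_1\to N_2\to N_3\to0$. Then there is a homomorphism from $\Lambda$ to a division ring $D$ such that $d(N)=\dim_D(D\otimes_\Lambda N)$.

Take $\Lambda=E*G$ and $d=\cost$. This function is integer valued by Theorem \ref{t:main}, normalized by Lemma \ref{l:free}, and satisfies the inequalities by (\ref{eq:subadd}). The two quantities $\cost(\Lambda^m/R)$ and $\cost_{\Lambda^m}(R)$ are subadditive under direct sums of presentations, and their sum $m$ is additive. So both are additive, and Malcolmson's theorem applies.

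If $a\in\Lambda$ is nonzero, every site is the leading site of some $\bar ga$. Hence (\ref{eq:diagonal}), applied to $\Sigma=\Lambda a$, gives $\cost(\Lambda/\Lambda a)=0$. This means that the image of $a$ in $D$ is nonzero, so $\Lambda$ embeds in $D$.

For the last assertion, take a central indeterminate $x_C$ for every left coset $C$ of every subgroup of $G$. Let $E'$ be the division ring of rational functions over $E$ in these indeterminates. The rule $\bar g\,x_C\,\bar g^{-1}=x_{gC}$ extends $E*G$ to a crossed product $E'*G$, which embeds in a division ring $D$ by what precedes. Suppose that $\sum_id_i\bar g_i=0$, where $d_i\in D_H$ and the cosets $Hg_i$ are distinct. The element $x_H$ commutes with $E*H$, hence with $D_H$. Multiplying on the left by its powers, we obtain
\[ \sum_i d_i\,\bar g_i\,\big(x_{g_i^{-1}H}\big)^k=0\qquad(k\geq0). \]
These indeterminates are distinct and commute, so their Vandermonde matrix is invertible. Thus every $d_i$ vanishes.
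\end{proof}

When $G$ is locally indicable, the last assertion shows that $D_G$ is \textit{Hughes-free}: if $H$ is the kernel of a homomorphism from a finitely generated subgroup onto $\mathbb Z$, and $t$ maps to a generator, then the powers of $\bar t$ are independent over $D_H$. This proves \cite[Conjecture 1(A)]{J} for the groups considered here.

We prove the Atiyah conjecture in a form which can be iterated along extensions.

\begin{theorem}\label{t:atiyah}
Let $G$ be as in Theorem \ref{t:malcev}. Then every matrix over $\mathbb C[G]$ has integral von Neumann rank. More generally, let $1\to\Delta\to\Gamma\to G\to1$ be an extension of countable groups. If every matrix over $\mathbb C[\Delta]$ has integral von Neumann rank, then so does every matrix over $\mathbb C[\Gamma]$.
\end{theorem}

\begin{proof}
For a von Neumann algebra with a faithful normal tracial state $\tau$, the rank $\rk$ of a matrix of affiliated operators is the unnormalized trace of its support projection. It is subadditive, does not increase under multiplication, and is unchanged under trace preserving inclusions. Write $\mathcal U(\Gamma)$ for the algebra of operators affiliated with the group von Neumann algebra.

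Let $E$ be the division closure of $\mathbb C[\Delta]$ in $\mathcal U(\Delta)$. By a result of Linnell \cite{L93}, see \cite[Lemma 10.39]{Luck}, the hypothesis on $\Delta$ implies that $E$ is a division ring. When $\Delta$ is trivial, $E=\mathbb C$. Conjugation by $\Gamma$ preserves $E$. So a choice of lifts $\bar g\in\Gamma$ defines a crossed product $\Lambda=E*G$ containing $\mathbb C[\Gamma]$, and a homomorphism $\Lambda\to\mathcal U(\Gamma)$. Let $M$ be an $n\times m$ matrix over $\mathbb C[\Gamma]$, and $R=\Lambda^nM$. By Theorem \ref{t:main}, it suffices to prove that
\begin{equation}\label{eq:compare}
\rk M\leq\cost_{\Lambda^m}(R)\qquad\text{and}\qquad m-\rk M\leq\cost(\Lambda^m/R).
\end{equation}

Let $B$ be a matrix with rows $z_1,\dots,z_l\in\Lambda^m$, and let $W\subset G\times[l]$ be a random subset defined on a $G$-space $\Omega$. We work in the algebra $\mathcal U$ of operators affiliated with $L^\infty(\Omega)\rtimes\Gamma$, which contains $\mathcal U(\Gamma)$. Let $p_i\in L^\infty(\Omega)$ be the indicator of the event $(e,i)\in W$. Then $\bar gp_i\bar g^{-1}$ is the indicator of $(g,i)\in W$, and the matrix $P=\diag(p_1,\dots,p_l)$ has rank $\dens W$. Since $\Delta$ acts trivially on $\Omega$, the ring $E$ commutes with $L^\infty(\Omega)$.

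Let $R'$ be a submodule of $\Lambda^m$, and let $v\in\Lambda^m$ belong almost surely to $E[W]B+R'$. Denote by $\mathcal S$ the left $\mathcal U$-submodule of $\mathcal U^m$ generated by $R'$ and the rows of $PB$. For each finite set of sites $F$ such that $v\in E[F]B+R'$, let $q_F$ be the indicator of the event $F\subset W$. For $(g,i)\in F$ and $\lambda\in E$, we have
\[ q_F\,\lambda\,\bar g\,z_i=\lambda\,q_F\,\bar g\,p_iz_i, \]
so that $q_Fv\in\mathcal S$. The countably many projections $q_F$ have supremum $1$, and the supremum of finitely many of them is an $L^\infty(\Omega)$-linear combination of them. Hence $qv\in\mathcal S$ for projections $q$ of trace arbitrarily close to $1$.

Suppose first that $E[W]B\supset R$ almost surely. Apply this observation to the rows of $M$, with $R'=0$. We get diagonal projections $\Pi$ of rank arbitrarily close to $n$ such that $\Pi M=XPB$ for some matrix $X$ over $\mathcal U$. Thus $\rk M\leq\dens W$.

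Suppose next that $E[W]B+R=\Lambda^m$ almost surely. Apply the observation to the rows of the identity matrix, with $R'=R$. We get diagonal projections $\Pi$ of rank arbitrarily close to $m$ such that $\Pi=XPB+X'M$. Thus $m\leq\dens W+\rk M$. Taking infima proves (\ref{eq:compare}).
\end{proof}

\begin{corollary}
Let $Q$ be a countable group of orientation preserving homeomorphisms of the circle with the Haagerup property. The group of all lifts of its elements to the line satisfies the strong Atiyah conjecture over $\mathbb C$, and its group algebra over every field embeds in a division ring. This applies in particular to the lift of Thompson's group $T$. The universal cover of $\mathrm{SL}_2(\mathbb R)$, as an abstract group, also satisfies the strong Atiyah conjecture over $\mathbb C$.
\end{corollary}

\begin{proof}
The group of lifts acts faithfully on the line and is a central extension of $Q$ by $\mathbb Z$, so Theorems \ref{t:malcev} and \ref{t:atiyah} apply. The group $T$ has the Haagerup property by \cite{F}. For the last assertion, a given matrix involves only a countable subgroup. This subgroup is left-orderable, and maps with cyclic kernel onto a countable subgroup of $\mathrm{SL}_2(\mathbb R)$, which has the Haagerup property by \cite{GHW}.
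\end{proof}

\end{document}
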